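\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\maj}{{\mathsf{maj}}}
\newcommand{\dist}{{\mathsf{dist}}}
\newcommand{\sign}{{\mathsf{sign}}}
\newcommand{\sh}{{\mathsf{sh}}}
\newcommand{\Ad}{{\mathsf{Ad}}}
\newcommand{\one}{{\mathbf{1}}}

\title[Major Index and Deletion Codes]{Major Index and Deletion Codes\\ beyond Levenshtein's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We study the redundancy of binary codes of length $n$ that correct $t$ deletions. Combining the insertion lemma for the major index with a many-valued sign, we prove that two deletions can be corrected with redundancy $(\frac{11}{4}+o(1))\log_2 n$, where the best coefficient known was $3$. For every fixed $t\ge2$ and $\varepsilon>0$, we also construct codes of redundancy $(2t-1+\varepsilon)\log_2 n$ that are encoded and decoded in deterministic polynomial time. This settles the problem of attaining Levenshtein's existence bound $2t\log_2 n$ by explicit codes, which was open for all $t\ge3$. As a byproduct, the construction extends to substitutions and to any fixed alphabet.
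\end{abstract}

\maketitle

\section{Introduction}
A set $C$ of binary words of length $n$ \emph{corrects $t$ deletions} if no two of its members have a common subsequence of length $n-t$. Its \emph{redundancy} is $n-\log|C|$, with logarithms to base 2. Let $\rho_t(n)$ be the least possible redundancy. In 1965 Levenshtein \cite{Lev} proved that, for fixed $t$,
\begin{equation}\label{eqn:Lev}
t\log n-O(1)\le\rho_t(n)\le 2t\log n+O(1),
\end{equation}
and that the Varshamov--Tenengolts codes attain the lower bound when $t=1$. For $t\ge2$, Alon \emph{et al.} \cite{ABGHK} lowered the upper bound by $\log\log n$. Its leading coefficient was improved only recently, by En Gad \cite{EG}, who obtained
\begin{equation}\label{eqn:EG}
\rho_t(n)\le(2t-1)\log n+O(\log\log n)
\end{equation}
by hashing substring counts linearly at random and then two-coloring the words that remain confusable.

These are existence results, and it is a long-standing problem to attain the upper bound in (\ref{eqn:Lev}) by codes with efficient encoding and decoding. Brakensiek, Guruswami and Zbarsky \cite{BGZ} achieved redundancy $O(t^2\log t\log n)$. The coefficient of $\log n$ was reduced to $8t$ by Sima and Bruck \cite{SB}, to $4t$ by Sima, Gabrys and Bruck \cite{SGB}, and to $4t-1$ by Song \emph{et al.} \cite{SPCH}. Guruswami and H{\aa}stad \cite{GH} solved the case $t=2$, with redundancy $4\log n+O(\log\log n)$. To our knowledge, every case $t\ge3$ has remained open.

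We use one of the tools with which Eu, Fu and Lo \cite[Section 3]{EFL} compute signed Mahonian polynomials over the words containing a given subsequence. They treat one inserted element by the insertion lemma of Han \cite{Han} and Haglund--Loehr--Remmel \cite[Corollary 4.2]{HLR}: if $\pi$ runs over the $m$ ways of inserting a new element into a permutation $W$ of $m-1$ elements, then
\begin{equation}\label{eqn:HLR}
\sum_{\pi}q^{\maj(\pi)}=q^{\maj(W)}(1+q+\cdots+q^{m-1}).
\end{equation}
For two inserted elements, they treat some words by an extension of this lemma and cancel the others by a sign-reversing involution. Our argument has a loosely similar division of labor, but separates words instead of counting them. An extended insertion lemma identifies most pairs of insertions, and a sign tells apart the words that it leaves confusable. This leads to Theorem \ref{thm:two}, which improves (\ref{eqn:EG}) for $t=2$. The sign can be computed efficiently, which leads to Theorem \ref{thm:explicit}, a solution of the construction problem for all $t$.

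\section{Preliminaries and Main Results}

\subsection{Words and codes.}
A \emph{factor} of a word is a subword of consecutive letters. An \emph{indel} is the insertion or deletion of one letter, and $\dist(U,V)$ is the least number of indels that turn $U$ into $V$. This distance does not change when a common prefix or suffix is removed. A set of words of equal length corrects $t$ deletions if and only if its members are at distance more than $2t$ from each other.

A family of codes $C_n$ is \emph{explicit} if there are deterministic algorithms, running in time polynomial in $n$, that compute a bijection $\{1,\dots,|C_n|\}\to C_n$ and recover the message from a corrupted codeword.

Throughout, $t$ and a rational $\varepsilon\in(0,1)$ are fixed and $n$ is large. We write $A\lesssim B$ if $A\le B(\log n)^{c}$ for a constant $c$ that depends only on $t$ and $\varepsilon$.

\subsection{Main results.}
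For two deletions we obtain the following bound.

\begin{thm}\label{thm:two} We have
\[
\rho_2(n)\le\Big(\frac{11}{4}+o(1)\Big)\log n.
\]
\end{thm}

These codes are larger than those given by (\ref{eqn:EG}) by a factor $n^{1/4-o(1)}$. The theorem asserts existence only, and it does not close the gap to the lower bound $2\log n$. Our second result concerns explicit codes.

\begin{thm}\label{thm:explicit} For every $t\ge2$ and $\varepsilon>0$, there is an explicit family of binary codes correcting $t$ deletions whose redundancy is at most
\[
(2t-1+\varepsilon)\log n
\]
for all sufficiently large lengths $n$.
\end{thm}

Thus explicit codes surpass Levenshtein's bound, and they come arbitrarily close to the coefficient in (\ref{eqn:EG}).

We prove Theorem \ref{thm:two} in Section 3 and Theorem \ref{thm:explicit} in Section 4. The latter proof uses only Sections 3.2 and 3.3. Section 5 treats substitutions and larger alphabets, and Section 6 describes what remains open.

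\section{Proof of Theorem \ref{thm:two}}
We cut a word into about $n^{3/4}$ blocks at the occurrences of certain markers, and we protect the major indices of the blocks by a linear code. Cutting at patterns and protecting hashes of the pieces goes back to \cite{BGZ}. The main work concerns the indels that create or destroy a marker.

\subsection{Insertion Lemma.}
For a binary word $G=G_1\cdots G_g$, put
\[
\maj(G):=\sum_{i=1}^g iG_i.
\]
This is the major index of any permutation of $g+1$ elements with descent set $\{i:G_i=1\}$. It is also the Varshamov--Tenengolts checksum, and in that form the next lemma is due to Levenshtein \cite{Lev}.

\begin{lem}\label{lem:insertion} Let $G$ be a binary word of length $g$.
\begin{enumerate}
\item As $G'$ runs over the distinct words obtained from $G$ by one insertion, $\maj(G')-\maj(G)$ takes each of the values $0,1,\dots,g+1$ once.
\item Distinct words obtained from $G$ by one deletion have distinct major indices.
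\end{enumerate}
\end{lem}

\begin{proof} (i) Insert a new largest element into a permutation with descent word $G$. This prepends 1 to $G$, appends 0, or replaces one letter by 01. So by (\ref{eqn:HLR}) all $g+2$ increments occur. There are at most $g+2$ words $G'$, since each arises by appending a letter or by inserting $1-G_i$ just before some $G_i$.

(ii) Two such words have a common subsequence of length $g-2$, to which (i) applies.
\end{proof}

For example, $G=101$ gives the words $1010$, $1001$, $0101$, $1101$, $1011$, with major indices $4,5,6,7,8$.

\subsection{Sign Lemma.}
Let $\Sigma$ be a finite set, whose elements we call \emph{tiles}, and let $\FF$ be a finite field of prime order. A \emph{rule} is a pair $r=(R,R')$ of disjoint nonempty subsets of $\Sigma$. We identify it with the vector $\one_{R'}-\one_R\in\FF^\Sigma$. Suppose that some rules are declared \emph{active}, and that $-r$ is active whenever $r$ is.

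\begin{defi} {\rm The \emph{closure} of $T\subset\Sigma$ is the least set $\overline T\supset T$ such that $R\subset\overline T$ implies $R'\subset\overline T$ for every active rule $(R,R')$. Join two active rules contained in $\overline T$ if they share a tile, and call the connected components \emph{clusters}. The set $T$ is \emph{$K$-tame} if every cluster spans a space of dimension at most $K$.}
\end{defi}

The following lemma replaces the two-coloring in \cite{EG}. Its proof is the familiar coloring of a Cartesian product of graphs by a sum of colors.

\begin{lem}\label{lem:sign} There is a map $\sign$ from the $K$-tame sets to $\ZZ_{2^K}$ such that $\sign(T)\ne\sign(T')$ whenever $(T\setminus T',T'\setminus T)$ is an active rule. For fixed $K$, it is computable in polynomial time from $T$ and the list of active rules.
\end{lem}

\begin{proof} Let $\Gamma$ be a cluster, with set of tiles $\Sigma_\Gamma$. The affine space $\one_{T\cap\Sigma_\Gamma}+\operatorname{span}\Gamma$ projects injectively onto at most $K$ coordinates, so it contains at most $2^K$ vectors with entries in $\{0,1\}$. Number these vectors lexicographically from 0, and let $s_\Gamma(T)$ be the number given to $\one_{T\cap\Sigma_\Gamma}$. Put $\sign(T):=\sum_\Gamma s_\Gamma(T)$.

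If $T$ and $T'$ differ by an active rule, they have the same closure, the same clusters and the same affine spaces. Hence exactly one summand changes. The closure is computed by applying rules until nothing is added, and the rest is Gaussian elimination.
\end{proof}

\subsection{Near words and segments.}
Let $E\ge4$ be an integer constant, to be specified in each application, and put
\[
b:=\lceil4\log n\rceil,\qquad k:=2(2E+1)(b+1).
\]
A word is \emph{repeat-free} if its factors of length $b$ at different positions are different. Two positions of a uniformly random word give the same factor with probability $2^{-b}$. Hence a random word of length $n+2k$ is repeat-free with probability $1-O(n^{-2})$.

Given a word $z$, a word $S$ is \emph{$e$-near at position $i$} if it is within distance $e$ of a factor of $z$ starting at $i$. In that case the factor of $S$ at offset $o$ is $e$-near at a position within $e$ of $i+o$. We shall use repeatedly that any $2E$ indels leave untouched some factor of length $b$ in a word of length at least $k/2$.

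\begin{lem}\label{lem:near} Let $z$ be repeat-free.
\begin{enumerate}
\item If a word of length at least $k$ is $E$-near at $i$ and at $i'$, then $|i-i'|\le2E$.
\item If $PO$ is $e$-near and $OS$ is $e'$-near, where $|O|\ge k/2$ and $e+e'\le2E$, then $POS$ is $(e+e')$-near.
\end{enumerate}
\end{lem}

\begin{proof} Choose a factor of length $b$ untouched by both sequences of indels, inside $O$ in case (ii). It occurs only once in $z$, so both sequences match it with the same place. This gives (i). For (ii), use the first sequence to the left of that factor and the second to its right.
\end{proof}

Suppose that some words of length $k$ are designated as \emph{markers}. A \emph{block} of a word is a factor running from an occurrence of a marker to the next such occurrence, both included.

\begin{lem}\label{lem:segments} Let $z,z'$ be repeat-free words that begin with the same marker and end with the same marker, and let $\dist(z,z')=e\le E$. Then their common markers occur in the same order in both. Let $(U_1,V_1),\dots,(U_c,V_c)$ be the pairs of unequal factors of $z$ and $z'$ that run from a common marker to the next one, both included. Then
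\[
\sum_{i=1}^c\dist(U_i,V_i)\le e.
\]
The blocks of $z$ that are not blocks of $z'$ are exactly the blocks of the $U_i$, and symmetrically for $z'$ and the $V_i$.
\end{lem}

\begin{proof} Fix $e$ indels turning $z$ into $z'$. Let $O$ be a common marker, with $z=POS$ and $z'=P'OS'$. An untouched factor of $O$ of length $b$ is matched with its only copy in $z'$. Hence $|P|$ and $|P'|$ differ by at most $e$. Cutting at that factor and restoring common prefixes and suffixes gives
\begin{equation}\label{eqn:cut}
\dist(PO,P'O)+\dist(OS,OS')\le e.
\end{equation}
If two common markers occurred in opposite orders, their starting points in $z$ would differ by at most $2e$. They would then overlap in at least $b$ letters, which forces the same relative position in $z'$. So the order is the same, and iterating (\ref{eqn:cut}) gives the inequality.

Finally, if a block of $U_i$ is a block of $z'$, then both of its markers are common. So it equals both $U_i$ and $V_i$, a contradiction.
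\end{proof}

We call the pairs $(U_i,V_i)$ the \emph{segments} of $(z,z')$. A marker in the interior of $U_i$ or $V_i$ is not common, so it is touched by one of the $e$ indels.

\subsection{Extended Insertion Lemma.}
For the rest of Section 3, put
\[
K:=\lceil1/\varepsilon\rceil,\qquad E:=5^{4K+1},\qquad \ell:=\lceil\tfrac14\log n\rceil,\qquad L:=2^\ell.
\]
The markers are the words $0^\ell11u11$ of length $k$ in which $u$ has no $\lfloor\ell/3\rfloor$ consecutive zeros. The \emph{address} of such a marker is the prefix of $u$ of length $3\ell$, an element of a set of size $L^3$.

\begin{lem}\label{lem:markers} Different occurrences of markers in a word are disjoint. Moreover, there is a map $\kappa$ from the markers to a cyclic group of order $\lesssim1$ with the following property. If one indel changes the multiset of markers of a word, then it changes the sum of $\kappa$ over that multiset.
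\end{lem}

\begin{proof} Consider a marker, or a marker with one letter deleted. It begins with a run of $\ell-1$ or $\ell$ zeros, has no other run of $\ell-1$ zeros, and ends with 1. If two such factors of a word overlap, the initial zeros of the later one must lie in the initial run of the earlier one. So their starting points differ by at most one, and they coincide if both are markers.

It follows that a deletion destroys at most one occurrence $A$ and creates at most one occurrence $A'$. If it does both, then $A'$ overlaps what remains of $A$, so $\dist(A,A')\le4$. Insertions are symmetric. A marker is within distance 4 of $\lesssim1$ others. We can therefore choose nonzero values $\kappa(A)$ greedily so that markers within distance 4 get different values.
\end{proof}

A position of a word $z$ is a \emph{site of address $\alpha$} if some marker of address $\alpha$ is $E$-near at that position. Let $J:=\lceil\log n\rceil^{c_0}$, where $c_0$ is a sufficiently large integer constant.

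\begin{defi} {\rm A word of length $n+2k$ is \emph{typical} if it is repeat-free and satisfies the following conditions.
\begin{itemize}
\item Every factor of length at least $L\log^3n$ contains a marker.
\item Any $L$ consecutive positions contain at most $J$ sites.
\item There are at most $J$ sites of each address.
\end{itemize}}
\end{defi}

\begin{lem}\label{lem:typical} There are markers $A_0,A_1$ such that $A_0xA_1$ is typical for at least half of the words $x\in\{0,1\}^n$.
\end{lem}

\begin{proof} Take a uniformly random word of length $n+2k$. A given factor of length $k$ is a marker with probability at least $1/(32L)$. Considering disjoint factors, we see that the first condition fails with probability $e^{-\Omega(\log^2n)}$.

At a site there are $\lesssim1$ possibilities for the next $\ell-E$ letters. At a site of a given address there are $\lesssim1$ possibilities for the next $4\ell-E$ letters. So these events have probabilities $\lesssim1/L$ and $\lesssim1/n$, respectively. They are independent for positions that are congruent modulo $2k$. By the Chernoff bound in each residue class, the other two conditions fail with probability $O(n^{-2})$.

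The word begins and ends with markers with probability $\Omega(n^{-1/2})$. Conditioned on this, it is still typical with probability $1-o(1)$. Now average over the two markers.
\end{proof}

From now on, typical words are understood to have the form $A_0xA_1$. Every block has the form $AGA'$, with markers $A,A'$ and a \emph{gap} $G$. The address of the block is that of $A$. The \emph{bucket} $X_\alpha(z)$ is the set of blocks of $z$ of address $\alpha$. It has at most $J$ members and may be empty. Put
\[
T(z):=\{(\alpha,X_\alpha(z)):\alpha\in\{0,1\}^{3\ell}\},
\]
and let the tiles be all pairs that occur in $T(z)$ for some typical $z$.

Let $\Lambda:=\lceil L\log^3n\rceil+1$. List the gaps $G^{(1)},G^{(2)},\dots$ of a bucket $X$ in the lexicographic order of the markers preceding them, and define its \emph{weight} by
\begin{equation}\label{eqn:weight}
w(X):=\sum_i\Big(i\Lambda|G^{(i)}|+\maj(G^{(i)})\Big).
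\end{equation}
By Lemma \ref{lem:insertion}, as long as gaps are shorter than $\Lambda$, an insertion into a gap increases the weight by an integer in $[\Lambda,(J+1)\Lambda)$. This integer determines the gap and the result. The same holds for the decrease caused by a deletion.

Fix a prime $p$ with $2(J+1)\Lambda<p<4(J+1)\Lambda$, so that $2L\le p\lesssim L$. Let $N:\FF_{p^3}\to\FF_p$ be the norm, and put
\[
v(a):=(1,a,a^2,N(a))\in\FF_p^8\qquad(a\in\FF_{p^3}).
\]
These are the columns of a double-error-correcting code of Dumer \cite{Dumer}. We include the short proof.

\begin{lem}\label{lem:Dumer} Any four of the vectors $v(a)$ are linearly independent over $\FF_p$.
\end{lem}

\begin{proof} Any three are independent by Vandermonde's determinant. Suppose that $\sum_{i=1}^4u_iv(a_i)=0$ with all $u_i\ne0$, and put $\beta_i=a_i-a_4$. Then $\sum_{i\le3}u_i\beta_i=\sum_{i\le3}u_i\beta_i^2=0$, whence
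\[
u_3(u_1\beta_1^2+u_2\beta_2^2)+(u_1\beta_1+u_2\beta_2)^2=0.
\]
The coefficient of $\beta_1\beta_2$ is nonzero. So $\beta_1/\beta_2$ has degree at most 2 over $\FF_p$, and therefore lies in $\FF_p$. Thus $a_i=a_4+s_i\beta_2$ with distinct $s_i\in\FF_p$, and $\sum_iu_is_i^j=0$ for $j=0,1,2$. Since $N(a_4+s\beta_2)$ is a cubic in $s$ with leading coefficient $N(\beta_2)\ne0$, the same equation holds for $j=3$. This contradicts Vandermonde's determinant.
\end{proof}

Fix a prime $Q$ between $L^3n^\varepsilon$ and $2L^3n^\varepsilon$. Make the following choices uniformly and independently.
\begin{itemize}
\item An injection $\alpha\mapsto a_\alpha$ of the addresses into $\FF_{p^3}$, and scalars $\lambda_\alpha\in\FF_p\setminus\{0\}$. We put $c_\alpha:=\lambda_\alpha v(a_\alpha)$.
\item A vector $g(A)\in\FF_p^8$ for every marker $A$.
\item An element $h(\alpha,X)\in\FF_Q$ for every tile.
\end{itemize}
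For a typical word $z$, define
\[
H_1(z):=\sum_\alpha w(X_\alpha(z))\,c_\alpha+\sum_Ag(A),\qquad H_2(z):=\sum_\alpha h(\alpha,X_\alpha(z)),
\]
where $A$ runs over the initial markers of the blocks of $z$. Both are sums of contributions of the tiles in $T(z)$.

For any fixed nonzero vector $(u_\alpha)$ over $\FF_p$, we have
\begin{equation}\label{eqn:anti}
\Pr\Big(\sum_\alpha u_\alpha c_\alpha=0\Big)=O(p^{-8}).
\end{equation}
Indeed, the event is impossible if only one entry is nonzero. Otherwise choose two nonzero entries and condition on all other columns. The two remaining columns are uniform over $\Omega(p^8)$ ordered pairs, and by Lemma \ref{lem:Dumer} at most two pairs give a prescribed sum.

\begin{pro}\label{pro:extended} Let $z\ne z'$ be typical words with the same set of markers, with $\dist(z,z')\le4$ and $H_1(z)=H_1(z')$. Then they differ in a single bucket. Its two versions have equal weight, and their gaps differ by two deletions followed by two insertions.
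\end{pro}

\begin{proof} By Lemma \ref{lem:segments}, the markers occur in the same order, and the distances between corresponding gaps sum to at most 4. Replace each pair of corresponding gaps by a longest common subsequence. Let $w^\circ_\alpha$ be the weights given by (\ref{eqn:weight}) for these shortened gaps. Since $z$ and $z'$ have equal length, each is recovered by the same number $s\le2$ of insertions.

The integer vectors $(w(X_\alpha(z))-w^\circ_\alpha)$ and $(w(X_\alpha(z'))-w^\circ_\alpha)$ have entries in $[0,p)$. Their supports are exactly the buckets that receive insertions. By Lemma \ref{lem:Dumer} the two vectors are equal. If their support has $s$ elements, then each entry determines one insertion, and $z=z'$. Hence $s=2$ and the support is a single bucket.
\end{proof}

\subsection{Rules that change the markers.}
In this subsection a rule means a pair
\[
(T(y)\setminus T(y'),\,T(y')\setminus T(y)),
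\]
where $y,y'$ are typical words at distance at most 4 that have different sets of markers and the same sum of $\kappa$. The changes of $H_1$ and $H_2$ depend only on the rule. We call the rule \emph{active} if both changes vanish. Linear algebra is over $\FF_p$ unless stated otherwise.

For each rule fix one such pair $(y,y')$, and call its segments the segments of the rule. There are at most four segments, and each word in a segment has at most five blocks. For each segment $(U,V)$, fix a shortest sequence of indels from $U$ to $V$ that leaves the two end markers untouched. This gives at most four indels in all. Call one of them \emph{loud} if it changes the multiset of markers, and \emph{quiet} otherwise. The set of markers changes while the sum of $\kappa$ does not. So Lemma \ref{lem:markers} shows that
\begin{equation}\label{eqn:loud}
\text{every rule has at least two loud indels.}
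\end{equation}

The \emph{shadow} of a tile $(\alpha,X)$ has two parts. The \emph{marker part} is the indicator vector of the initial markers of the blocks in $X$. The \emph{weight part} is the vector indexed by addresses with entry $w(X)$ at $\alpha$ and zeros elsewhere. Extend this to a linear map $\sh$ on $\FF_p^\Sigma$. Every coordinate of a shadow belongs to an address. The marker part of the shadow of a rule is nonzero and has entries $0,\pm1$.

Now fix a typical word $z$, to which nearness will refer. A sequence of rules $r_i=(R_i,R_i')$ is \emph{generated} if
\[
R_i\subset T(z)\cup R_1'\cup\dots\cup R_{i-1}'\quad\text{for all }i.
\]
Suppose that the blocks in $R_i$ are $e$-near. By Lemma \ref{lem:near}(ii), the first word $U$ of each segment of $r_i$ is $5e$-near, so all words in its sequence of indels are $(5e+4)$-near. By induction, all blocks present after $j$ rules are $(5^j-1)$-near. Call a rule $(R,R')$ \emph{near} if the blocks in $R$ are $(5^{4K}-1)$-near. All words in its sequences of indels are then $E$-near. Every rule in a generated sequence of length at most $4K+1$ is near.

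Divide the positions of $z$ into $O(L^3)$ intervals of length at most $L$, called \emph{cells}, all but the last having length $L$. The cell of a segment $(U,V)$ of a near rule is the one containing the least position at which $U$ is $E$-near. For a cell $I$, let $\Ad(I)$ be the set of addresses of the sites within distance $10\Lambda$ of $I$. It contains the addresses of all markers of any segment with cell $I$.

Two cells are \emph{adjacent} if their sets $\Ad$ meet. They are \emph{close} if they are joined by a path of at most three adjacencies. We use the same terms for segments with these cells. As $z$ is typical, $|\Ad(I)|\lesssim1$ and each cell is close to $\lesssim1$ cells.

\begin{lem}\label{lem:count} Let $r_1,\dots,r_j$ be generated, with $j\le4K+1$. Given $r_1,\dots,r_{j-1}$ and the cells of the segments of $r_j$, there are $\lesssim L^2$ possibilities for $r_j$. More precisely, each quiet indel has $\lesssim L$ choices, and all other data have $\lesssim1$ choices.
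\end{lem}

\begin{proof} At most $j$ tiles of each address are present. So there are $\lesssim1$ choices for each word $U$, which consists of at most five present blocks with addresses in a given set $\Ad(I)$. Any indel in it has $\lesssim L$ choices. A loud indel takes place inside a marker of the word before or after it. That word is $E$-near, so the offset of this marker is determined up to $O(1)$ by one of the $\lesssim1$ sites around $I$. Hence a loud indel has $\lesssim1$ choices.

The segments determine which addresses change. There are $O(1)$ choices for the old tiles at these addresses, and the new tiles are then determined. Finally, apply (\ref{eqn:loud}).
\end{proof}

Given a family of near rules, join close segments, and call the resulting connected classes of segments \emph{places}. Form the bipartite multigraph on the rules and the places with one edge for each segment. If it is connected and there are $j$ rules, then there are at most $3j+1$ places. In the case of equality we call the family a \emph{tree}. The multigraph is then acyclic, and every rule has four segments with one indel each. A \emph{forest} is a family whose connected components are trees.

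\begin{lem}\label{lem:forest} Let $r_1,\dots,r_j$ be a forest.
\begin{enumerate}
\item The marker parts of $\sh(r_1),\dots,\sh(r_j)$ are linearly independent.
\item Let $r$ be a near rule with $\sh(r)=\sh(f)$, where $f$ is a linear combination of the $r_i$. Then $f=\pm r_i$ for some $i$. Moreover, $r$ has four pairwise nonadjacent segments, and they are adjacent to the four segments of $r_i$, respectively.
\end{enumerate}
\end{lem}

\begin{proof} Let $f$ be a nontrivial combination, and consider the rules with nonzero coefficient. Call a segment of one of them \emph{private} if its place contains no other segment of these rules. If there is one such rule, it has four private segments. If there are several, then by acyclicity two of them have at least three private segments each.

Let a private segment have cell $I$. No other segment of these rules affects an address in $\Ad(I)$. If its indel is loud, the marker part of $\sh(f)$ is nonzero at such an address. If its indel is quiet, the segment is a single block with one indel in its gap, so the weight part is nonzero at such an address. By (\ref{eqn:loud}), among any three segments of a rule one is loud. This proves (i).

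In (ii) we have $f\ne0$, since $\sh(r)\ne0$. Every private segment must then be adjacent to a segment of $r$. A segment of $r$ cannot be adjacent to two private segments, as these are not close. So there are at most four private segments, and $f$ is a multiple of one $r_i$. Comparing marker parts shows that the multiplier is $\pm1$. Finally, if two segments of $r$ were adjacent, two segments of $r_i$ would be close.
\end{proof}

\begin{pro}\label{pro:tame} Uniformly over typical words $z$, the set $T(z)$ is $K$-tame with probability $1-o(1)$.
\end{pro}

\begin{proof} A \emph{witness} is a generated, linearly independent sequence $r_1,\dots,r_j$ of one of the following two kinds.
\begin{itemize}
\item[(a)] It is connected, $j\le4K+1$, and it is not a tree with at most $K$ rules. The first $j-1$ rules form a forest, and their shadows do not span $\sh(r_j)$.
\item[(b)] The first $j-1$ rules form a tree, $j\le K+1$, and $\sh(r_j)=\pm\sh(r_i)$ for some $i<j$.
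\end{itemize}
This notion does not involve the random choices. We first show that, with probability $1-o(1)$, no witness consists of active rules.

The rules of a witness have entries $0,\pm1$, so some $j\times j$ minor is a nonzero integer of bounded size. They are therefore independent modulo $Q$ as well. Hence they all preserve $H_2$ with probability $Q^{-j}$, independently of $H_1$. Given the columns $c_\alpha$, Lemma \ref{lem:forest}(i) shows that the first $j-1$ rules preserve $H_1$ with probability $p^{-8(j-1)}$ over the choice of $g$.

\smallskip
Case (a). If the marker part of $\sh(r_j)$ is independent of the earlier ones, then $g$ supplies a further factor $p^{-8}$. Otherwise, subtract from $r_j$ the combination of earlier rules with the same marker part. The shadow of the difference has a nonzero weight part $(u_\alpha)$. If all the rules are active then $\sum_\alpha u_\alpha c_\alpha=0$, and (\ref{eqn:anti}) supplies a factor $O(p^{-8})$. So the witness is active with probability
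\[
O(p^{-8j}Q^{-j})=O(L^{-11j}n^{-\varepsilon j}).
\]
If there are $P$ places, the cells can be chosen in $\lesssim L^{3P}$ ways. By Lemma \ref{lem:count} there are then $\lesssim L^{3P+2j}$ witnesses, and the expected number of active ones is
\[
\lesssim L^{3(P-3j)}n^{-\varepsilon j}.
\]
If $P\le3j$, this is $\lesssim n^{-\varepsilon}$. Otherwise $P=3j+1$ and $j>K$, and it is $\lesssim L^3/n\lesssim n^{-1/4}$.

\smallskip
Case (b). There are $\lesssim L^{11(j-1)+3}$ choices for the tree. By Lemma \ref{lem:forest}(ii), the cells of $r_j$ have $\lesssim1$ choices, and its four segments affect disjoint sets of addresses. Hence the change of weight caused by a quiet indel is prescribed by $\pm\sh(r_i)$. Given the old tile, this change determines the result of the indel. So by Lemma \ref{lem:count} there are $\lesssim1$ choices for $r_j$. The expected number of active witnesses is
\[
\lesssim L^{11(j-1)+3}\,p^{-8(j-1)}Q^{-j}\le n^{-\varepsilon j}.
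\]

\smallskip
Suppose now that no witness is active. Go through all active rules in the closure of $T(z)$ in a generated order. Keep a rule if it is linearly independent of those kept before. A discarded rule contains no new tile, so the kept rules form a generated sequence. Each of their components is generated too, because rules that share a tile have adjacent segments. We claim that the components are always trees with at most $K$ rules.

Let $r$ be the first kept rule at which this fails. The blocks present before $r$ are $(5^K-1)$-near, so $r$ is near. Suppose that the earlier shadows span $\sh(r)$. By Lemma \ref{lem:forest}(ii), $\sh(r)=\pm\sh(r_i)$ for an earlier rule $r_i$. Every earlier rule sharing a tile with $r$ then has a segment close to one of $r_i$. So the tree containing $r_i$, followed by $r$, is a witness of kind (b).

Suppose instead that they do not span $\sh(r)$. The earlier segments adjacent to a given segment of $r$ lie in a single place. Hence at most four earlier trees share a tile with $r$. Take these trees together with $r$. As long as the result is a tree with at most $K$ rules, add another earlier tree that is joined to $r$. By the choice of $r$, this ends in a witness of kind (a). The claim follows.

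By the claim, every discarded rule is near. By Lemma \ref{lem:forest}(ii), it equals a kept rule up to sign. So each cluster lies, up to signs, within one tree, and has dimension at most $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}.}
Call two distinct tiles \emph{twins} if they have the same address, the same markers, the same weight and the same value of $h$, and if their gaps differ by two deletions followed by two insertions. Apart from the condition on $h$, a tile has $\lesssim L^3$ candidate twins, because the weight determines the last insertion. So it has at least $K$ twins with probability $\lesssim(L^3/Q)^K\le1/n$.

Call a typical word $z$ \emph{good} if $T(z)$ is $K$-tame and each of its $L^3$ tiles has fewer than $K$ twins. By Proposition \ref{pro:tame} and Lemma \ref{lem:typical}, we can fix the random choices so that at least $2^{n-2}$ words are good.

Color the tiles with fewer than $K$ twins greedily by elements of $\ZZ_K$, so that twins get different colors. The \emph{tag} of a good word $z$ consists of $H_1(z)$, $H_2(z)$, the sum of $\kappa$ over its markers, the sum of the colors of its tiles, and $\sign(T(z))$.

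Let $z\ne z'$ be good words with $\dist(z,z')\le4$, and suppose that their tags agree in the first three entries. If they have the same markers, then by Proposition \ref{pro:extended} they differ in a single pair of tiles. These tiles are twins, so the fourth entries differ. If they have different markers, then they differ by an active rule, and the fifth entries differ by Lemma \ref{lem:sign}.

Hence the words $x$ for which $A_0xA_1$ is good and has a given tag form a code correcting two deletions. The number of tags is
\[
\lesssim p^8Q\lesssim n^{11/4+\varepsilon}.
\]
Take the most frequent tag. As $\varepsilon$ is arbitrary, the theorem follows.
\qed

\section{Proof of Theorem \ref{thm:explicit}}
Here we use the linear hash of substrings from \cite{EG}, together with Lemma \ref{lem:sign}. We bound the failure of tameness by a count whose conditional expectations can be computed. This count serves both to choose the hash and to encode.

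\subsection{A computable test for tameness.}
Put $K:=\lceil1/\varepsilon\rceil$ and $E:=(4t+4)^{K+1}$, and let $b,k$ be as in Section 3.3. Let $Q$ be the least prime exceeding $n^{2t-1+\varepsilon}$. Linear algebra is now over $\FF_Q$.

In this section every word of length $k$ is a marker, so the blocks of a word are its factors of length $k+1$. The tiles are all words of length $k+1$, and $T(z)$ is the set of blocks of $z$. For a map $h$ from the tiles to $\FF_Q$, put $H(z):=\sum_{B\in T(z)}h(B)$.

A rule now means a pair $(R,R')$ of disjoint sets obtained as follows. Take between 1 and $2t$ pairs $(U_i,V_i)$ of words with lengths in $[k+1,(2t+2)k]$ and $\dist(U_i,V_i)\le2t$, and put
\[
R=\bigcup_iT(U_i),\qquad R'=\bigcup_iT(V_i).
\]
The rule is active if $h$ has equal sums over $R$ and $R'$. Since $k=O(\log n)$, the tiles and the rules can be listed in polynomial time.

Let $z\ne z'$ be repeat-free words with the same first $k$ and last $k$ letters, and let $\dist(z,z')\le2t$. The indels touch at most $2tk$ markers of either word. So by Lemma \ref{lem:segments},
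\begin{equation}\label{eqn:isrule}
(T(z)\setminus T(z'),\,T(z')\setminus T(z))\text{ is a rule, which is active if }H(z)=H(z').
\end{equation}

\begin{defi} {\rm A \emph{recipe} describes at most $2t$ pairs $(U,V)$ in terms of an unspecified word $z$ of length $n+2k$. For each pair it gives the starting position and the length, at most $(2t+3)k$, of a factor of $z$. It also gives at most $E$ indels that turn this factor into $U$, and at most $2t$ more that produce $V$. For each $z$, the recipe yields the vector $\one_{R'}-\one_R$, with $R,R'$ as above.

A \emph{script} is a sequence of $K+1$ recipes in which each recipe after the first has a starting position within $(2t+4)k$ of a starting position in an earlier recipe. It \emph{succeeds} on $(z,h)$ if its $K+1$ vectors are linearly independent and orthogonal to $h$.}
\end{defi}

Let $\Phi(z,h)$ be the number of successful scripts plus the number of pairs of positions of $z$ that start equal factors of length $b$. There are $\lesssim n^{2t+(2t-1)K}$ scripts. For any $z$ and uniformly random $h$, each succeeds with probability at most $Q^{-K-1}$. Hence, for uniformly random $z$ and $h$,
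\begin{equation}\label{eqn:mean}
\mathbb{E}\,\Phi(z,h)\lesssim n^{1-\varepsilon(K+1)}+n^{-2}\le2n^{-\varepsilon}.
\end{equation}

\begin{lem}\label{lem:test} If $\Phi(z,h)=0$, then $z$ is repeat-free and $T(z)$ is $K$-tame.
\end{lem}

\begin{proof} The first assertion is immediate. Put $e_j:=(4t+4)^j-1$. Build the closure of $T(z)$ by processing active rules $(R,R')$ one at a time, each with $R$ already present. Group the processed rules into clusters. We show by induction that every cluster has some dimension $j\le K$ and that its tiles are $e_j$-near.

Consider the next rule. Let $j\le K$ be the largest dimension of a cluster that shares a tile with it, with $j=0$ if there is none. The tiles of $R$ are $e_j$-near. Each $U_i$ is covered by at most $4t+4$ of them, with consecutive overlaps of length at least $k/2$. By Lemma \ref{lem:near}(ii), $U_i$ is $(4t+4)e_j$-near at some position, and so $V_i$ is $e_{j+1}$-near at the same position. As $e_{j+1}\le E$, this gives a recipe for the rule.

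If the rule introduces a tile that was not present, it is independent of the earlier rules, and the merged cluster has dimension at least $j+1$. So the assertion about nearness is preserved.

Suppose that the merged cluster has dimension more than $K$. Starting from any of its rules, choose independent rules one by one, each sharing a tile with an earlier choice. We can continue until $K+1$ rules have been chosen. Indeed, otherwise every rule sharing a tile with the chosen ones would lie in their span, and so would contain no other tile. By connectedness the whole cluster would lie in that span.

By Lemma \ref{lem:near}(i), the recipes of two rules that share a tile have starting positions within $(2t+3)k+2E\le(2t+4)k$ of each other. The chosen rules thus give a successful script, a contradiction.
\end{proof}

\subsection{Encoding.}
The function $\Phi$ is a sum of polynomially many indicators. Each depends on $O(\log n)$ specified letters of $z$. Once these letters are fixed, it is a constant or the indicator of a system of linear equations in $h$. Consequently, if any letters of $z$ and any values of $h$ are prescribed, the conditional expectation of $\Phi$ can be computed exactly in polynomial time.

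Fix the values of $h$, and then the first $k$ and last $k$ letters of $z$, one at a time without increasing this expectation. By (\ref{eqn:mean}), we obtain $h$ and words $A_0,A_1$ of length $k$ such that
\[
\phi(x):=\Phi(A_0xA_1,h)
\]
has mean at most $1/2$ over $x\in\{0,1\}^n$. The next lemma is Cover's enumerative encoding \cite{Cover}, with exact counts replaced by a pessimistic estimator in the sense of Raghavan \cite{Rag}.

\begin{lem}\label{lem:encode} There is an injection of $\{1,\dots,2^{n-1}\}$ into $\{x:\phi(x)=0\}$ that can be computed and inverted in polynomial time.
\end{lem}

\begin{proof} For a word $u$ of length at most $n$, let $M(u)$ be the sum of $1-\phi(x)$ over all $x\in\{0,1\}^n$ with prefix $u$. This integer is computable in polynomial time. We have $M(u)=M(u0)+M(u1)$, and $M\ge2^{n-1}$ at the empty word.

Start with the empty word $u$ and the message $i$. If $i\le M(u0)$, append 0 to $u$. Otherwise subtract $\max(M(u0),0)$ from $i$ and append 1. Each step preserves $1\le i\le M(u)$. After $n$ steps we reach a word $x$ with $1\le i\le1-\phi(x)$, so $\phi(x)=0$ and $i=1$. The message equals 1 plus the sum of the amounts subtracted, and these can be recomputed from $x$.
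\end{proof}

\subsection{Proof of Theorem \ref{thm:explicit}.}
For a word $x$ with $\phi(x)=0$, put $z=A_0xA_1$ and let the tag of $x$ be $(H(z),\sign(T(z)))$. By Lemmas \ref{lem:test} and \ref{lem:sign}, the tag is defined and computable in polynomial time. By (\ref{eqn:isrule}), distinct such words at distance at most $2t$ have distinct tags. There are at most $2^KQ$ tags.

Let $n_0$ be the desired length of the code, and put
\[
n':=\lceil(2t-1+2\varepsilon)\log n_0\rceil,\qquad n:=n_0-n'.
\]
In polynomial time, the greedy algorithm finds $2^{n'}/(n')^{O(t)}\ge2^KQ$ words of length $n'$ at pairwise distances more than $4t$. Represent the tags by these words. Encode a message as $x\tau$, where $x$ is given by Lemma \ref{lem:encode} and $\tau$ represents its tag.

Suppose that two codewords satisfy $\dist(x\tau,x'\tau')\le2t$. Then $\tau$ is within distance $2t$ of a suffix of $x'\tau'$, whose length differs from $n'$ by at most $2t$. So $\dist(\tau,\tau')\le4t$, and $\tau=\tau'$. It follows that $\dist(x,x')\le2t$, and hence $x=x'$. Thus the code corrects $t$ deletions.

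To decode, run through the polynomially many words of length $n_0$ within distance $t$ of the received word. For each, compute a candidate message from its first $n$ letters as in Lemma \ref{lem:encode}, and test whether encoding it gives that word. Exactly one word passes. The redundancy is $n'+1$, and replacing $\varepsilon$ by $\varepsilon/3$ finishes the proof.
\qed

\section{A Byproduct}
An \emph{edit} is an insertion, a deletion or a substitution of one letter. The redundancy of a code $C$ of length $n$ over $q$ letters is $n\log q-\log|C|$.

\begin{thm}\label{thm:edits} For fixed $q\ge2$, $t\ge2$ and $\varepsilon>0$, there is an explicit family of codes over $q$ letters that correct $t$ edits and have redundancy at most $(2t-1+\varepsilon)\log n$ for all large $n$.
\end{thm}

\begin{proof} In Sections 3.3 and 4, replace indels by edits and allow constants to depend on $q$. We used three properties of indels. Each touches one letter or one space and shifts positions by at most one. A word of length $m$ admits $O(m)$ of them. The distance is unaffected by common prefixes and suffixes. All three hold for edits, and the number $q^{k+1}$ of tiles is still polynomial in $n$.

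In Lemma \ref{lem:encode} there are now $\lfloor q^n/2\rfloor$ messages. Go through the letters $a$ in order. Append $a$ if $i\le M(ua)$, and otherwise subtract $\max(M(ua),0)$ from $i$ and try the next letter. Some letter is appended, since $\sum_a\max(M(ua),0)\ge M(u)$. Finally, take $n'=\lceil(2t-1+2\varepsilon)\log_qn_0\rceil$. The remaining steps are unchanged.
\end{proof}

\section{Two Remarks}
The coefficient $11/4$ comes from the following balance. A word is confusable with about $L^{14}$ others through changes at two markers. Proposition \ref{pro:tame} tolerates slightly less than one surviving confusion per block, and there are about $L^3$ blocks. So about $L^{11}$ tags are needed. The extended insertion lemma uses a factor $L^8$ of them, and the remaining factor $L^3$ suffices for two insertions in one bucket. We have not determined the true coefficient of $\log n$ in $\rho_2(n)$, which is now confined to $[2,11/4]$. Nor have we lowered the coefficient in (\ref{eqn:EG}) for $t\ge3$.

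The algorithms in Theorem \ref{thm:explicit} run in polynomial time for fixed $t$ and $\varepsilon$, but the degree is large and grows as $\varepsilon\to0$. It would be desirable to reach the same redundancy in nearly linear time. It also remains open to make the codes of Theorem \ref{thm:two} explicit. Their tiles have length about $n^{1/4}$, so the method of Section 4 does not apply to them as it stands.

\end{document}
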